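\documentclass[a4paper,10pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rad}{rad}
\newcommand{\Gd}{\widehat{\Gamma}_d}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Fx}{\mathfrak{x}}
\newcommand{\Fy}{\mathfrak{y}}
\numberwithin{equation}{section}

\title{An Almost Polynomial Isomorphism Test\\ for Graphs of Moderate Degree}
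\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Grohe, Neuen and Schweitzer (FOCS 2018) showed that isomorphism of $n$-vertex graphs of maximum degree $d$ can be tested in time $n^{\operatorname{polylog}(d)}$, and Hajiaghayi and JafariRaviz (2026) lowered the exponent to $\CO(\log d)$. We lower it by another exponential: we give a deterministic test running in time $2^{\widetilde{\CO}((\log d)^2)}\cdot n^{\CO(\log\log d)}$. In particular, time $n^{\CO(\log\log n)}$, which was previously reached only for polylogarithmic degree, suffices for all degrees up to $2^{\sqrt{\log n}/\log\log n}$.
\end{abstract}

\section{Introduction}

The dependence of isomorphism testing on the maximum degree $d$ has been studied since Luks \cite{Luks82} proved that the problem is in polynomial time for every fixed $d$. For 35 years the best bound was $n^{\CO(d/\log d)}$ \cite{BKL83}. Building on Babai's quasipolynomial time algorithm \cite{Babai16}, Grohe, Neuen and Schweitzer \cite{GNS18} made the exponent polylogarithmic in $d$, and they asked whether it can be made independent of $d$. Very recently, Hajiaghayi and JafariRaviz \cite{HJ26} obtained the running time $n^{\CO(\log d)}$, and hence $n^{\CO(\log n)}$ for all graphs.

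The exponent $\log d$ is the natural limit of Luks's recursion, on which all these algorithms are based. The recursion may pass through $\log n/\log d$ levels, and on each level it may have to enumerate a group such as $\GL(\log d,2)$, which has degree about $d$ and order $d^{\Theta(\log d)}$. The costs of the levels multiply to $n^{\Theta(\log d)}$. Babai's techniques concern alternating groups and do not help here. Paying $d^{\CO(\log d)}$ \emph{once} cannot be avoided without a faster test for general graphs, but it is not clear that this price has to be paid on every level. We show that it does not.

\begin{theorem}\label{thm:graphs}
Isomorphism of $n$-vertex graphs of maximum degree $d\ge3$ can be tested deterministically in time
\[2^{\CO((\log d\,\log\log d)^2)}\cdot n^{\CO(\log\log d)}.\]
\end{theorem}

Up to doubly logarithmic factors, the logarithm of the running time drops from the product $\log n\cdot\log d$ to the sum $\log n+(\log d)^2$. This improves on \cite{HJ26} for all unbounded $d\le n^{1/(\log\log n)^3}$. For polylogarithmic degree, the obstacle case singled out in \cite{GNS18}, the running time becomes $n^{\CO(\log\log\log n)}$.

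As usual, we work with the \emph{String Isomorphism Problem}. Its input consists of a group $G\le\Sym(\Omega)$ and two strings $\Fx,\Fy\colon\Omega\to\Sigma$, and its output is the set $\Iso_G(\Fx,\Fy)$ of elements of $G$ that transform $\Fx$ into $\Fy$. The groups arising from graphs of maximum degree $d$ lie in Luks's class $\Gd$, which means that their composition factors embed into $S_d$. Theorem~\ref{thm:strings} solves the problem for these groups within the above time bound.

Our algorithm does not use Luks's recursion. It maintains a group containing the automorphism group of the input, together with a \emph{witness} showing that the two groups differ. Typically the witness is a vector in a module over a finite field. We rewrite the witness so that larger and larger normal subgroups act trivially, until its stabilizer can be read off. This process does not branch, and exact bounds on the ranks of chief factors keep the witnesses from growing. Its only expensive steps concern groups with logarithmically many composition factors, which we call \emph{short}.

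Short groups can still have order $n^{\Theta(\log d)}$, and handling them is the second contribution of this work. The typical case is a product of $q$ groups acting on a tensor product of $q$ spaces. We show that enumerating just one of the groups turns a tensor into a matrix on at most $q/2$ of the spaces, without increasing the dimension. Hence only $\log q$ groups are ever enumerated. A coloring argument ensures $q=\CO((\log d)^2)$, and this gives the exponent $\log\log d$.

Several ingredients have predecessors. Clifford theory was used to compute stabilizers of vectors by Luks \cite{Luks92} and Miyazaki \cite{Miyazaki01}. Our dynamic program over subsets follows Luks's hypergraph algorithm \cite{Luks99} and is related to the subset lattices of \cite{GNS18}; one of its steps is a simple case of the multiple-coset problem of \cite{Wiebking20}. Counting characters of an abelian subgroup to bound the dimension of a module for a symmetric group is also a known device (cf.\ \cite{KMT20}).

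We fall short of two natural goals. The exponent of $n$ in Theorem~\ref{thm:graphs} is not constant, and the theorem does not improve the bound $n^{\CO(\log n)}$ for general graphs.

\paragraph{Outline}
Section~\ref{sec:structure} analyzes the chief factors of irreducible linear groups. Section~\ref{sec:thin} contains the halving argument for tensors, and Section~\ref{sec:short} extends it to all short groups. In Section~\ref{sec:algorithm} we describe the rewriting of witnesses and prove Theorem~\ref{thm:strings}. Theorem~\ref{thm:graphs} is derived in Section~\ref{sec:applications}.

\section{Preliminaries}

\subsection{Parameters}

Logarithms are binary. Throughout, $n$ is the degree of the input group $G\in\Gd$. We may assume $d\ge16$, and we put
\[N:=n+2^{(\log d)^2\log\log d}.\]
A quantity is \emph{small} if it is $N^{\CO(1)}$ and \emph{affordable} if it is $N^{\CO(\log\log d)}$. All implied constants are absolute. Our aim is an affordable running time.

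\subsection{Group theory}

For background see \cite{DM96,KlLi90}. Groups act on the right. We write $H_X$ and $H_{(X)}$ for the setwise and the pointwise stabilizer of $X$, and $H^X$ for the group induced on $X$. The class $\Gd$ is closed under subgroups and quotients \cite{Luks82}, so it contains every section of $G$.

A chief factor has the form $T^r$ for a simple group $T$, abelian or not, and we call $r$ its \emph{rank}. A \emph{component} of $H$ is a subnormal quasisimple subgroup, and $E(H)$ is the product of all components. We use the following standard facts freely. The composition factors and the chief factors of a subdirect product occur among those of its constituents. A subdirect product of non-abelian simple groups is a direct product of full diagonal subgroups (Scott's lemma). In particular, a proper subgroup of a non-abelian $T^r$ has a non-surjective projection to one or two of the factors. A group of automorphisms acting trivially on all factors of a normal series is nilpotent.

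A simple group is a \emph{giant} if it is isomorphic to $A_k$ with $k\ge15$. Its \emph{natural domain} is the set of its $k$ subgroups of index $k$.

\begin{definition}
The \emph{length} $\len(H)$ is a sum over the composition factors of $H$, where a factor of prime order $p$ contributes $\log p$ and a non-abelian factor contributes $1$. The \emph{weight} $\wt(H)$ is a sum over the non-abelian composition factors, where a giant $A_k$ contributes $k$ and any other factor contributes $1$. The group $H$ is \emph{short} if $\len(H)=\CO(\log N)$.
\end{definition}

The next two theorems depend on the classification of finite simple groups.

\begin{theorem}[\cite{Pyber93,GMP17,GPRV18}]\label{thm:length}
A permutation group of degree $k$ has length $\CO(k)$, and length $\CO(\log k)$ if it is primitive. In particular, an irreducible linear group on a finite space $V$ has length $\CO(\log|V|)$.
\end{theorem}

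\begin{theorem}\label{thm:simple}
Let $T\le S_m$ be a non-abelian simple group.
\begin{enumerate}
\item $|\Out(T)|\le m$, and $\Out(T)$ has a normal series whose factors are cyclic or of order $4$ \cite{AG89,KlLi90}.
\item If $T$ is not a giant, then $|T|=m^{\CO(\log m)}$ \cite{Cameron81}.
\item If $T$ has an absolutely irreducible projective representation of degree $\delta>1$, then $\wt(T)=\CO(\delta)$, and the stabilizer of this representation in $\Out(T)$ has order $\delta^{\CO(1)}$ \cite[Sections 5.1, 5.3, 5.4]{KlLi90}.
\end{enumerate}
Moreover, every $6$-transitive group contains the alternating group \cite{Cameron81}.
\end{theorem}

The last claim in Part 3 only concerns groups of Lie type. Their Lie rank is $\CO(\delta)$, which bounds the number of diagonal automorphisms. In cross characteristic the field size is $\CO(\delta)$ by the Landazuri--Seitz bounds. In defining characteristic, a field automorphism that fixes the representation has order $\CO(\log\delta)$ by Steinberg's tensor product theorem.

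By Part 2, every $H\in\Gd$ satisfies
\begin{equation}\label{eq:order}
\log|H|=\CO\big(\len(H)+\wt(H)(\log d)^2\big).
\end{equation}

\subsection{Algorithms for groups and modules}

Groups are given as quotients $K/K_0$ with $K_0\trianglelefteq K\le G$, and actions are given by the images of generators. Besides the basic permutation group algorithms \cite{Seress03} we need the following.

\begin{theorem}[\cite{KL90,Kantor85,BLS87}]
In a quotient of permutation groups one can compute in polynomial time a chief series refining a given normal series, the simple factors of the chief factors, the natural domains of those that are giants, the components, cores of subgroups, centralizers of normal sections, and intersections with normal subgroups. One can also write an element of $LM$ as a product if $M$ is normal. A subgroup of index $m$ can be computed with $(nm)^{\CO(1)}$ steps and membership tests.
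\end{theorem}

All our modules are over finite fields of characteristic at most $d$.

\begin{theorem}[\cite{Ronyai90,CIK97,BL08}]\label{thm:modules}
Over a finite field of characteristic $p$ one can compute, deterministically in time polynomial in $p$ and the input length, composition series of modules, isomorphisms between modules, the radical of a matrix algebra, and an explicit Wedderburn decomposition of a semisimple algebra.
\end{theorem}

Finally, we apply a general isomorphism test to instances with $(d\log N)^{\CO(1)}$ points, where its running time is small.

\begin{theorem}[\cite{HJ26}]\label{thm:general}
String Isomorphism for subgroups of $S_m$, and hence the intersection of two cosets in $S_m$, can be computed in time $2^{\CO((\log m)^2)}$.
\end{theorem}

One may use the earlier bound $2^{\CO((\log m)^3)}$ \cite{Babai16,Helfgott17} instead, with $N=n+2^{(\log d)^3}$. The first factor in Theorem~\ref{thm:graphs} then becomes $2^{\CO((\log d)^3\log\log d)}$, and nothing else changes.

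\section{The structure of irreducible groups}\label{sec:structure}

We start with two general lemmas.

\begin{lemma}\label{la:wreath}
Let $H$ act faithfully on a disjoint union or a direct sum of $b$ parts, which it permutes transitively. Let $R$ be the kernel of the action on the parts, and let $P$ be the group induced on one part by its stabilizer. To every chief factor $T^r$ of $H$ inside $R$ one can assign a chief factor $T^{r'}$ of $P$ with $r\le br'$. On non-abelian chief factors the assignment is injective.
\end{lemma}

\begin{proof}
A chief series of $P$, transported to all parts, cuts out a series of normal subgroups of $H$ inside $R$. The quotient that belongs to a chief factor $W$ of $P$ embeds into $W^b$. Its projections are $P$-invariant, so it is trivial or subdirect. If it is subdirect and $W$ is non-abelian, then it is a product of simple groups which $H$ permutes transitively, and hence a single chief factor.
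\end{proof}

\begin{lemma}\label{la:weight}
A permutation group of degree $k$ has weight $\CO(k)$. Every finite group $H$ satisfies $\wt(H/E(H))=\CO(\len(H))$.
\end{lemma}

\begin{proof}
Factors that are not giants are accounted for by the length. So it suffices to bound the sum $g(P)$ of the degrees of the giants among the composition factors of a group $P$. Clearly $g(P)=\CO(\log|S|)$ if $S$ is a Sylow $2$- or $3$-subgroup of $P$. For $P\le S_k$ this gives $g(P)=\CO(k)$. For $P\le\GL(V)$ choose the prime different from the characteristic. Then $S$ is completely reducible, and $g(P)=\CO(\log|V|)$ by Theorem~\ref{thm:length}.

Let $C$ consist of the elements of $H$ that centralize all abelian chief factors and normalize all components. By the above, $g(H/C)=\CO(\len(H))$. The last term of the derived series of $C$ centralizes the Fitting subgroup $F(H)$ and induces inner automorphisms on $E(H)$. Since $F(H)E(H)$ contains its own centralizer, this term lies in $F(H)E(H)$. So $C/E(H)$ is solvable.
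\end{proof}

\subsection{Tensor decompositions}\label{sec:clifford}

Let $K$ act absolutely irreducibly on a space $Z$ over a finite field $F$. Let $K_0\le\dots\le K_q=K$ be a series of normal subgroups such that $K_0$ acts by scalars, and put $C_j:=C_K(K_j/K_{j-1})$. By Clifford's theorem the algebra $\mathcal A_j\subseteq\End(Z)$ spanned by $K_j$ is semisimple. We call the series \emph{homogeneous} if every $\mathcal A_j$ has center $F$.

Suppose the center of some $\mathcal A_j$ is larger. It is a product of isomorphic fields, of degree $e$ over $F$, say. After extending $F$ by degree $e$, the central idempotents split $Z$ into at least $\max\{2,e\}$ summands. These are permuted transitively by $K$, and the stabilizer of each is absolutely irreducible on it. We call the passage to such a summand and its stabilizer a \emph{Clifford step}. We may repeat Clifford steps, with a series chosen for the current stabilizer, until the series is homogeneous. This yields a decomposition $Z=\bigoplus_{i\in I}Z^{(i)}$ that is permuted transitively by the original group, over an extension field of degree at most $|I|$.

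\begin{lemma}\label{la:tensor}
If the series is homogeneous, then $Z=Z_1\otimes\dots\otimes Z_q$ and every element of $K$ acts as a tensor product of matrices. On $Z_j$ the group $K_{j-1}$ acts by scalars, the matrices of $K_j$ span $\End(Z_j)$, and the image of $C_j$ in $\PGL(Z_j)$ has order at most $(\dim Z_j)^2$. This image is trivial if $K_j/K_{j-1}$ is perfect.
\end{lemma}

\begin{proof}
The $\mathcal A_j$ form a chain of full matrix algebras from $F$ to $\End(Z)$. So $\mathcal A_j=\mathcal A_{j-1}\otimes\End(Z_j)$, where the second factor is the centralizer of $\mathcal A_{j-1}$ in $\mathcal A_j$. The group $K$ normalizes all these factors and therefore acts by tensor products. Write $X_k$ for a matrix of $k$ on $Z_j$. The claims on $K_{j-1}$ and $K_j$ follow because these groups span $\mathcal A_{j-1}$ and $\mathcal A_j$.

For $k\in C_j$ there is a character $\chi_k$ of $K_j/K_{j-1}$ with $X_h^{-1}X_kX_h=\chi_k(h)X_k$ for all $h\in K_j$. If $\chi_k=\chi_{k'}$, then $X_kX_{k'}^{-1}$ is central and hence scalar. Matrices with distinct characters are linearly independent, so at most $(\dim Z_j)^2$ characters occur.
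\end{proof}

\subsection{Chief factors}

The bounds on ranks in the next theorem contain no hidden constants. This matters because they will be applied polynomially many times in a row.

\begin{theorem}\label{thm:structure}
\begin{enumerate}
\item Suppose the series is homogeneous and all $K_j/K_{j-1}$ are chief factors. Let $D=\dim Z$ and let $H$ be the image of $K$ in $\PGL(Z)$. Then $\len(H)=\CO(\log D)$. The rank $r$ of a chief factor of $H$ satisfies $r\le D$, and $2^r\le D$ if the factor is non-abelian. For $K\le G$ the kernel of $K\to H$ can be computed in polynomial time.
\item Let $H$ be an irreducible linear group of degree $D$ over a finite field. The rank $r$ of a chief factor satisfies $r\le D$, and $r\le D/2$ if the factor is non-abelian. A chief series has $\CO(\log D)$ non-abelian factors $W$, and these satisfy $\sum_W\sqrt{\wt(W)}=\CO(\sqrt D)$.
\end{enumerate}
\end{theorem}

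\begin{proof}
The bounds on ranks are proved for both parts together, by induction on $|H|$.

\emph{Part 1.} The group $H$ is a subdirect product of the images $P_j$ of $K$ in $\PGL(Z_j)$. Fix $j$ with $\delta:=\dim Z_j>1$. The chief factor $W=K_j/K_{j-1}$ embeds into $P_j$. So the kernel of $K\to P_j$ lies in $C_j$, where it has index at most $\delta^2$, and it can be computed.

Suppose $W$ is abelian. By Lemma~\ref{la:tensor} it has order exactly $\delta^2$ and is the image of $C_j$. Thus it has rank $2a$ with $2^a\le\delta$, and $P_j/W$ acts faithfully and irreducibly on it. Theorem~\ref{thm:length} gives $\len(P_j)=\CO(\log\delta)$. By Part 2 for the smaller group $P_j/W$, all ranks in $P_j$ are at most $2a\le\delta$, and the non-abelian ones are at most $a$.

Suppose $W=T^r$ is non-abelian. Then $Z_j$ is a tensor product of $r$ projective representations of $T$ of the same degree $\delta_0\ge2$, and $P_j\le\Aut(T)\wr S_r$. By Theorem~\ref{thm:simple}, $P_j/W$ is an extension of a solvable group of order $\delta_0^{\CO(r)}$ by a subgroup of $S_r$. Hence $\len(P_j)=\CO(\log\delta)$. All ranks are at most $2r\le2^r\le\delta$, and the non-abelian ones are at most $r$. This proves Part 1.

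In both cases $E(P_j)\le W$ and $\wt(W)=\CO(\delta)$, and the remaining chief factors of $P_j$ have total weight $\CO(\log\delta)$ by Lemma~\ref{la:weight}. The dimensions $\delta$ multiply to $D$, so $\sum\sqrt{\wt}=\CO(\sqrt D)$ holds for the groups of Part 1.

\emph{Part 2.} Working over the endomorphism field, we may assume that $H$ is absolutely irreducible. Apply Clifford steps with respect to chief series. We obtain $b$ summands of dimension $D/b$, and the group induced on one summand is cyclic-by-(a group as in Part 1). Lemma~\ref{la:wreath} gives the bounds on ranks inside the kernel of the action on the summands. In a subgroup of $S_b$, every rank $r$ satisfies $p^r\mid b!$ for some prime $p$, and every non-abelian rank satisfies $4^r\mid b!$. So $r\le b$ and $r\le b/2$, respectively.

For the last assertion refine the action on the summands into primitive levels of degrees $k_1,\dots,k_t$, from the bottom to the top. A primitive group of degree $k$ has length $\CO(\log k)$ and at most two minimal normal subgroups. So it satisfies $\sum\sqrt{\wt}=\CO(\sqrt k)$ by Lemma~\ref{la:weight}. By Lemma~\ref{la:wreath}, level $i$ contributes $\CO(\log k_i)$ non-abelian chief factors and adds $\CO(\sqrt{k_i\cdots k_t})$ to the sum. The kernel contributes $\CO(\log(D/b))$ factors and adds $\CO(\sqrt D)$. Summing over all levels completes the proof.
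\end{proof}

\section{Tests for thin groups}\label{sec:thin}

\begin{definition}
A series $K_0\le\dots\le K_q=K$ of normal subgroups is \emph{$\beta$-thin} if $|K_j:K_{j-1}|\le\beta$ and $|K:C_K(K_j/K_{j-1})|\le\beta$ for all $j$.
\end{definition}

\begin{definition}
Let $K$ act on a set $X$ and let $x\in X$. A \emph{test for $(K,x)$} consists of a subgroup $L\le K$ and a function $\varphi$ on $X$ that is constant on all $L$-orbits, but not on $x^K$. Its \emph{index} is $|K:L|$.
\end{definition}

The goal of this section is to find a test of moderate index for a \emph{line}, that is, a one-dimensional subspace of a module. A test converts the line into a non-constant string on the cosets of $L$.

\subsection{The high-level idea}

Let $P_1\times\dots\times P_q$ act on $Z_1\otimes\dots\otimes Z_q$, and consider a tensor. Contracting the first factors in all possible ways produces a subspace of the product of the remaining factors. This costs nothing, and by counting dimensions the subspace stays proper until about half of the factors are gone. When the next contraction would give the whole space, we look at the algebra of matrices on the remaining factors that preserve the current subspace. If this algebra has a non-zero radical, the radical provides a proper subspace and we continue, again at no cost. If it is semisimple, we fix one factor at cost $|P_j|$ and obtain a canonical matrix from the commutant. A matrix on half of the factors is a tensor of at most the original size, so we can start again.

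\subsection{Pulling back tests}

\begin{observation}\label{obs:pull}
Let $K'\le K$ and let $\psi\colon X\to X'$ be a $K'$-equivariant map that is not constant on $x^K$. If $K'$ fixes $\psi(x)$, then comparing $\psi(y)$ with $\psi(x)$ is a test for $(K,x)$ of index $|K:K'|$. Otherwise, composing $\psi$ with a test of index $m$ for $(K',\psi(x))$ gives a test of index $m|K:K'|$ for $(K,x)$.
\end{observation}

We let our maps return a dummy value wherever they are undefined.

Let $\ell$ be a line in a $K$-module $U$ that is not fixed by $K$. We call $U$ \emph{reduced} if $\ell$ generates $U$ and all proper quotients of $U$ have dimension at most one. We can always pass to a reduced module by taking a quotient of the submodule generated by $\ell$. A reduced module has an irreducible submodule $Z$ with $\dim U/Z\le1$. If $\dim Z>1$, then $Z$ has no non-zero invariant complement, so every non-zero submodule contains $Z$.

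\subsection{The halving argument}

\begin{theorem}\label{thm:test}
Let $K\le G$ act on a module $U$ of dimension at most $D$. Let $K_0\le\dots\le K_q=K$ be a $\beta$-thin series such that $K_0$ acts by scalars, and let $\ell$ be a line that is not fixed by $K$. Then there is a test for $(K,\ell)$ of index at most $d(\beta D^3)^{1+\log q}$. It can be constructed and evaluated in time polynomial in this bound and the input length.
\end{theorem}

\begin{proof}
We prove a slightly stronger statement by induction on $q$. We only assume that the composition factors of $U$ have dimension at most $D$, and that $|K:C_j|\le\beta\gamma_j$ for numbers $\gamma_j\ge1$. We construct a test of index at most
\begin{equation}\label{eq:index}
d\,\gamma_1\cdots\gamma_q\,(\beta D^3)^{1+\log q}.
\end{equation}
The assumptions are inherited by subgroups, with the intersected series. By reducing the module and extending the field, we may assume that $U$ is reduced and that its submodule $Z$ is absolutely irreducible. Let $p$ be the characteristic.

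\medskip\noindent\emph{Case 1: $U\ne Z$.}
Twisting by a character does not change the action on lines, so assume that $K$ is trivial on $U/Z$. Then $K_0$ acts trivially, and the lines outside $Z$ are the points of an affine space over $Z$. Let $j$ be minimal such that $K_j$ acts non-trivially. The actions of $K_j$ and $C_j$ commute.

If $C_j$ is trivial on $Z$, then it acts by translations. Choose an $\mathbb F_p$-affine function to $\mathbb F_p$ that separates two points of $\ell^K$. It is invariant under a subgroup of index at most $p$ in $C_j$, so it is a test of index at most $d\beta\gamma_j$.

Otherwise $Z$ is a semisimple $C_j$-module without trivial constituents. So some element of the group algebra of $C_j$ acts as $1$ on $Z$ and as $0$ on $U/Z$. Its kernel is a line outside $Z$ that is fixed pointwise by $K_j$. It follows that $K_j$ is non-trivial on $Z$ and hence fixes no non-zero vector of $Z$. Thus this line is the fixed space of $K_j$, and it is $K$-invariant. Since $U$ is reduced, $\dim Z=1$. The affine space is therefore a copy of the field, $K$ acts on it by a non-trivial character $\chi$, and $\ell$ is a non-zero point. For a prime $e$ dividing $|\chi(K)|$, the function $z\mapsto z^{|\chi(K)|/e}$ is a test of index $e\le d$.

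\medskip\noindent\emph{Case 2: $U=Z$.}
Apply Clifford steps with the intersected series to obtain $Z=\bigoplus_{i\in I}Z^{(i)}$.

First suppose that the summands have dimension one. A line is determined by its projections to all $Z^{(i)}\oplus Z^{(i')}$, so one of these projections is not constant on $\ell^K$. It is equivariant under a subgroup of index at most $D^2$. We finish by Observation~\ref{obs:pull} and Case 1.

Otherwise project $\ell$ to a summand in which it has a non-zero image, and pass to the stabilizer of this summand. This costs a factor of at most $D$ in the index. We keep the names $K$, $Z$ and $\ell$. Now Lemma~\ref{la:tensor} applies. Drop the tensor factors of dimension one and renumber the others, along with their $\gamma_j$, so that
\[Z=Z_1\otimes\dots\otimes Z_t,\qquad 2\le\delta_1\le\dots\le\delta_t,\qquad\delta_j:=\dim Z_j,\qquad t\le q.\]
The image $P_j$ of $K$ in $\PGL(Z_j)$ has order at most $\beta\gamma_j\delta_j^2$.

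For $j=1,2,\dots$ write $Z'=Z_{j+1}\otimes\dots\otimes Z_t$. We maintain a non-zero proper subspace $S<Z_j\otimes Z'$ with $\dim S\le\delta_1\cdots\delta_{j-1}$, obtained from $\ell$ by a $K$-equivariant map. Initially $S=\ell$. Since $K$ is irreducible on $Z$, it does not fix $S$. Let $K'$ be the kernel of $K\to P_j$, and let
\[\mathcal C:=\{b\in\End(Z')\mid S(1\otimes b)\subseteq S\}.\]
We apply the first of the following rules whose condition holds.
\begin{enumerate}
\item[(a)] If $K'$ fixes $S$, then Observation~\ref{obs:pull} gives a test of total index at most $D|P_j|$, and we stop. This always happens for $j=t$.
\item[(b)] If the smallest subspace $S'\le Z'$ with $S\le Z_j\otimes S'$ is proper, then continue with $S'$. Note that $\dim S'\le\delta_j\dim S$.
\end{enumerate}
If neither rule applies, then
\begin{equation}\label{eq:half}
\delta_{j+1}\cdots\delta_t=\dim Z'\le\delta_j\dim S\le\delta_1\cdots\delta_j.
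\end{equation}
\begin{enumerate}
\item[(c)] If $\rad\mathcal C\ne0$, then continue with the subspace $Z'\cdot\rad\mathcal C$. It is non-zero and proper, and it satisfies the dimension bound by \eqref{eq:half}.
\item[(d)] Otherwise $\mathcal C$ is semisimple, and we recurse as follows.
\end{enumerate}
The maps in (b) and (c) are defined on all subspaces, and they are equivariant under all tensor products of invertible matrices.

In Case (d), every $k\in K'$ acts on $Z_j\otimes Z'$ as some $1\otimes X_k$, up to a scalar. As $K'$ moves $S$, some $X_k$ lies outside $\mathcal C$. By the double centralizer theorem there is a matrix $b\in\End(Z')$ that commutes with $\mathcal C$, but not with $X_k$. Define
\[\psi\big(S(1\otimes g)\big):=g^{-1}bg\qquad\text{for }g\in\GL(Z'),\]
and let $\psi$ be undefined on all other subspaces. This is well defined because the stabilizer of $S$ in $\GL(Z')$ lies in $\mathcal C$. To evaluate $\psi$, view a subspace together with its $\delta_j$ coordinate maps to $Z'$ as a module for the Kronecker quiver, and compute an isomorphism by Theorem~\ref{thm:modules}.

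The map $\psi$ is $K'$-equivariant, and $K'$ moves the line through $(1,b)$ in $F\oplus\End(Z')$. By \eqref{eq:half} and the ordering of the dimensions,
\[\dim\End(Z')\le\dim Z\le D\qquad\text{and}\qquad t-j\le t/2.\]
The group $K'$ acts on the new module through $P_{j+1}\times\dots\times P_t$. Intersecting the kernels of the maps $K'\to P_i$ one after another gives a normal series with $t-j$ factors whose bottom term acts trivially. The centralizer of the factor that belongs to $P_i$ has index at most $|P_i|\le\beta\gamma_i\delta_i^2$. The induction hypothesis and Observation~\ref{obs:pull} give a test of total index at most
\[D\cdot\beta\gamma_j\delta_j^2\cdot d\prod_{i>j}\gamma_i\delta_i^2\cdot(\beta D^3)^{\log q}.\]
This is at most \eqref{eq:index}, since $\prod_i\delta_i^2\le D^2$.

Each field extension divides the dimension of the current irreducible module by at least its degree, and this dimension never increases. So the total degree of all extensions is at most $D$, and the running time is as claimed.
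\end{proof}

\section{Short groups}\label{sec:short}

We now turn to arbitrary short groups. A module is called small if its dimension over the prime field is small.

\begin{theorem}\label{thm:short}
Let $K_0\trianglelefteq K\le G$ be such that $H=K/K_0$ is short. Let $U$ be a small $K$-module on which $K_0$ acts by scalars, and let $\ell$ be a line that is not fixed by $K$. There are a transitive $H$-set $X$ and an equivariant map $\ell'\mapsto\Fx_{\ell'}$ from lines to strings on $X$ such that $\Fx_\ell$ is not constant. Constructing $X$, evaluating the map, and solving String Isomorphism for $H$ on $X$ all take affordable time.
\end{theorem}

The proof has three steps. We first remove most of the large alternating groups from the action, then pass to a subgroup with a thin series, and finally solve the resulting instances of String Isomorphism. We may assume that $U$ is reduced, with irreducible submodule $Z$.

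\subsection{First step: supports}

Let $E_1,\dots,E_r$ be those components of $H$ whose central quotient is a giant, and let $E$ be their product. Let $\Delta_i$ be the natural domain for $E_i$ and let $\Delta$ be the disjoint union of the $\Delta_i$. Then $H$ acts on $\Delta$, and we have $r=\CO(\log N)$ and $|\Delta|\le rd$.

Choose $\pi\in\{3,5\}$ different from the characteristic. By a \emph{cycle} we mean a $\pi$-cycle on some $\Delta_i$. The Schur multiplier of a giant has order $2$, so a cycle has a unique lift of order $\pi$ to every quasisimple cover, and the lifts of disjoint cycles commute. In this way we regard a cycle both as an element of $H$ and as a matrix on $U$. The matrix is taken in the last term of the derived series of the matrix group induced by the preimage of $E_i$; this term is quasisimple or trivial.

For $S\subseteq\Delta$ let $B(S)\le E$ be generated by the cycles that avoid $S$. Let $U(S)$ be the quotient of $U$ by the sum of the spaces $U(1-c)$ over these cycles $c$. The stabilizer of $S$ in $K$ acts on $U(S)$, and the preimage of $B(S)$ acts on it by scalars.

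\begin{lemma}\label{la:support}
One can find in small time a set $S\subseteq\Delta$ of size $\CO(\log N)$ with a small $H$-orbit such that the projection to $U(S)$ is not constant on $\ell^K$.
\end{lemma}

\begin{proof}
Choose an inclusion-maximal family $\mathcal F$ of disjoint cycles with $\theta:=\prod_{c\in\mathcal F}(1-c)\ne0$, and let $S_0$ be the set of points moved by these cycles. Let $t_i$ be the number of cycles of $\mathcal F$ on $\Delta_i$. Extend $\mathcal F$ to a family with $m_i:=\lfloor|\Delta_i|/\pi\rfloor\ge3$ disjoint cycles on each $\Delta_i$. Over the algebraic closure these cycles are simultaneously diagonalizable. By maximality, some common eigenvector is moved by exactly the cycles in $\mathcal F$.

Elements of $E_i$ induce all even permutations of the $m_i$ cycles, and they can invert any two of them. Counting the resulting characters, we get
\[\dim U\ \ge\ \prod_{t_i>0}\binom{m_i}{t_i}2^{t_i-1}\ \ge\ \prod_{t_i>0}(2m_i/t_i)^{t_i/2}.\]
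Hence $|S_0|=\CO(\log N)$, and $\prod_i\binom{|\Delta_i|}{\pi t_i}\le\prod_{t_i>0}(4m_i/t_i)^{\pi t_i}$ is small. The sequence $(t_i)$ has at most $2^{r+|S_0|}$ rearrangements. So the $H$-orbit of $S_0$ is small.

By maximality, the kernel of $U\to U(S_0)$ lies in $\ker\theta$. We claim that the conjugates of this kernel intersect trivially. This is clear if $\mathcal F$ is empty. Otherwise a perfect group acts non-trivially on $U$, so $\dim Z>1$ and $U\theta\subseteq Z$. As $\theta$ is diagonalizable, $\theta^2\ne0$, and thus $Z\theta\ne0$. The intersection is a submodule that does not contain $Z$, which proves the claim.

Consider the plane spanned by two distinct lines of $\ell^K$. By the claim there are two conjugates $S_1,S_2$ of $S_0$ such that $U\to U(S_1)\oplus U(S_2)$ is injective on this plane. Take $S=S_1\cup S_2$.
\end{proof}

Fix such a set $S$ and put $B:=B(S)$.

\subsection{Second step: coloring}

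Fix a chief series of $H/E$. We form an $H$-set $\Lambda$ from the components $E_1,\dots,E_r$, the natural domains of all giants occurring as simple factors in this series, and all other non-abelian simple factors of the series. Then $E$ acts trivially on $\Lambda$, and $|\Lambda|=\CO(\log N)$ by Lemma~\ref{la:weight}.

Color $\Lambda\cup S$ with $Q:=\lceil(\log d)^4\rceil$ colors, as evenly as possible. Let $H_1\le H$ be the stabilizer of the coloring of $\Lambda$, and let $H_2\le H_1$ be the stabilizer of $S$ and of the whole coloring. Both have affordable index, because $Q^{\CO(\log N)}$ is affordable.

\begin{lemma}\label{la:thin}
For some small $\beta$, one can compute $\beta$-thin series with $\CO((\log d)^2)$ factors from $E$ to $H_1$ and from $B$ to $H_2$.
\end{lemma}

\begin{proof}
Let $Y$ be $H_1/E$ or $H_2/B$, and let $R$ be the kernel of its action on $\Lambda$ or on $\Lambda\cup S$, respectively. Put $s:=\log N$ and $\rho:=1+s/Q$.

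In the first case $R=H_{(\Lambda)}/E$. In the second case $R$ is an extension of the solvable group $E_{(S)}/B$, which has order at most $24^r$, by a subgroup of $H_{(\Lambda)}/E$. This subgroup contains all elements that are even on every $\Delta_i$, so it is normal with an abelian quotient. In both cases $R$ is short, and its non-abelian composition factors are those of $H_{(\Lambda)}/E$. None of them is a giant, as a giant moves its own natural domain. So they are points of $\Lambda$, and a non-abelian chief factor of $Y$ inside $R$ consists of points of a single color. The group $Y/R$ has degree $\CO(s)$ and orbits of size $\CO(\rho)$. Using Theorem~\ref{thm:length} and Lemma~\ref{la:weight} we conclude that
\[\len(Y)=\CO(s),\qquad\wt(Y)=\CO(s),\qquad\wt(W)=\CO(\rho)\ \text{ for every chief factor $W$ of $Y$}.\]

Define the \emph{cost} of a chief factor $W$ as $\log|W|+\log|Y:C_Y(W)|$. If $W=T^u$ is non-abelian, then $Y/C_Y(W)\le\Aut(T)\wr S_u$. By \eqref{eq:order} the cost is $\CO(\wt(W)(\log d)^2)$, which is $\CO(s)$.

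If $W$ is abelian, then $P:=Y/C_Y(W)$ is irreducible of degree $\CO(s)$, and its chief factors are chief factors of $Y$. Theorem~\ref{thm:structure}(2) gives
\[\wt(P)=\CO\big(\min\{\sqrt{\rho s},\ \rho\log s\}\big).\]
For $s\ge Q$ the first bound is $\CO(s/(\log d)^2)$, and for $s<Q$ the second bound is $\CO(\log\log d)$. By \eqref{eq:order} and the choice of $N$, the cost of $W$ is $\CO(s)$ in either case. It is also $\CO(\log|W|\,(\log d)^2)$, because $P$ has length and weight $\CO(\log|W|)$ by Theorem~\ref{thm:length} and Lemma~\ref{la:weight} applied to $W\rtimes P$.

Thus every factor of a chief series costs $\CO(s)$, and the total cost is $\CO(s(\log d)^2)$. We cut the series greedily into $\CO((\log d)^2)$ segments of cost $\CO(s)$. Each segment has small order. The elements centralizing all chief factors of a segment form a normal subgroup of small index, which acts on the segment as a nilpotent group. This nilpotent group has order at most $2^{\len(Y)}$. So the centralizer of the segment has small index.
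\end{proof}

We apply Observation~\ref{obs:pull} to the projection $U\to U(S)$ and the preimage of $H_2$, using Theorem~\ref{thm:test} in its second alternative. This gives a test $(L,\varphi)$ for $(H,\ell)$ of affordable index. We may assume $B\le L\le H_2$, since $B$ fixes all lines of $U(S)$. Let $X$ be the set of right cosets of $L$ in $H$, and put
\[\Fx_{\ell'}(Lg):=\varphi\big((\ell')^{g^{-1}}\big).\]
This map is well defined and equivariant, and $\Fx_\ell$ is not constant.

\subsection{Third step: comparing the strings}

It remains to solve String Isomorphism on $X$. By enumerating cosets we may replace $H$ by $H_1$. Let $\eta$ denote the action of $H_1$ on $\Delta$.

\begin{lemma}\label{la:intersect}
Two cosets in $H_1$ can be intersected in small time.
\end{lemma}

\begin{proof}
For $R\trianglelefteq H_1$ consider the pairs of elements, one from each coset, that agree modulo $R$. These form a coset in $H_1\times H_1$, or there are none. For $R=\ker\eta$ we compute this set by Theorem~\ref{thm:general}. We then let $R$ descend through the intersections of $\ker\eta$ with the thin series of Lemma~\ref{la:thin}, and finally from $\ker\eta\cap E=Z(E)$ to $1$. Each step passes to a subcoset of small index with a membership test.
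\end{proof}

We use dynamic programming in the following form. Suppose a group $P$ acts on $X$ and on a directed acyclic graph. Suppose further that every node $v$ is equivariantly assigned a set $X_v\subseteq X$, and that the set of an inner node is the union of the sets of its children. For two strings $\Fx,\Fy$ let
\[\Theta(v,w):=\{g\in P\mid v^g=w\text{ and }\Fx(x)=\Fy(x^g)\text{ for all }x\in X_v\}.\]
We tabulate these cosets for $(\Fx,\Fy)$ and also for $(\Fx,\Fx)$. For an inner node $v$, the set $\Theta(v,w)$ consists of those $g$ with $v^g=w$ and $g\in\Theta(v',v'^g)$ for all children $v'$ of $v$. We can evaluate this recurrence at two kinds of nodes.

\emph{Narrow nodes.} Here the stabilizer of $v$ induces a small group on the children. We enumerate the possible bijections between the children of $v$ and those of $w$, intersect cosets for each of them, and take the union.

\emph{Wide nodes.} Here $P\le\Sym(\Delta)$, and $v,w$ have children $v_1,\dots,v_m$ and $w_1,\dots,w_m$ with $m\le Q|\Delta|$. Consider the bijections
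\[(v_i,\alpha)\mapsto(w_{\sigma(i)},\alpha^{g_i})\qquad(\alpha\in\Delta),\]
where $\sigma\in S_m$ and $g_i\in\Theta(v_i,w_{\sigma(i)})$. If there are any, they form a coset of a direct product of wreath products, which can be read off from the tables. The bijections $(v_i,\alpha)\mapsto(v_i^g,\alpha^g)$ with $v^g=w$ form a second coset. The intersection is $\Theta(v,w)$, and Theorem~\ref{thm:general} computes it in small time.

Narrow nodes arise as follows. Let $R'\le R$ be normal subgroups of a group such that $R/R'$ has order at most $\beta$ and a centralizer of index at most $\beta$. Let $v$ be an $R$-orbit, and let its children be the $R'$-orbits in it. The centralizer in the stabilizer of $v$ commutes with the transitive group $R/R'$, so it is semi-regular on the children. Hence the stabilizer induces a group of order at most $\beta^2$ on the children.

\begin{proof}[Proof of Theorem~\ref{thm:short}]
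We run the dynamic program for $H_1$ on the orbits of the terms of its thin series. All inner nodes are narrow, and Lemma~\ref{la:intersect} provides the intersections. The answer is the intersection of the results for all $H_1$-orbits. What is left are the leaves, which are the $E$-orbits.

Let $O,O'$ be $E$-orbits and fix $o\in O$. By enumerating the images of $o$ in $O'$, we reduce the computation of $\Theta(O,O')$ to String Isomorphism on $O$ for the stabilizer of $o$ in $H_1$. An element of $\ker\eta$ centralizes $E/Z(E)$, and hence $E$, because $E$ is perfect. If it fixes $o$, it therefore fixes $O$ pointwise. So the stabilizer of $o$ acts on $O$ through its image $P\le\Sym(\Delta)$.

We run a second dynamic program for $P$. View the coloring of $S$ as a set $c\subseteq\Delta\times[Q]$, and give the point $Lg\in X$ the label $c^g$. The upper nodes are the subsets $v$ of labels of points of $O$. The set $X_v$ consists of the points of $O$ whose label contains $v$, and the children of a proper subset of a label are its extensions by one element. These nodes are wide.

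If $v$ is the full label of a point $Lg$, then $X_v$ is an orbit of $(E\cap H_2)^g$. Below it we take the orbits of the groups $(E\cap R)^g$, where $R$ runs through the thin series from $B$ to $H_2$. These groups depend only on the coset $H_2g$, so the construction is equivariant. The resulting nodes are narrow, and the leaves are single points because $B\le L$. There are at most $|O|\,(2^{|S|}+\CO((\log d)^2))$ nodes in total, which is affordable.
\end{proof}

\section{String Isomorphism}\label{sec:algorithm}

Let $A\le G$ be a subgroup that is not known to the algorithm. Eventually $A$ will be the automorphism group of a string. Given an object that is fixed by $A$ but not by $G$, we show how to compute a group $G'$ with $A\le G'<G$.

\subsection{Witnesses}

An \emph{affine witness} is a point of an affine $G$-space over a prime field that is fixed by $A$ but not by $G$. Its \emph{size} is the dimension of the space. For example, an $A$-invariant subset of a $G$-set $I$ that is not $G$-invariant is an affine witness of size $|I|$ over $\mathbb F_2$.

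Now let $L<K\le G$, and let $Y$ and $I$ be the sets of right cosets of $L$ and $K$ in $G$. Only $I$ is listed explicitly. Let $Y_i$ be the fiber of $Y\to I$ over $i$, and put $Y_C:=\bigcup_{i\in C}Y_i$. A \emph{selection} is an $A$-invariant set $y=\{y_i\mid i\in I\}$ with $y_i\in Y_i$. It is not $G$-invariant, since $L\ne K$. The groups $G_i^{Y_i}$ are its \emph{local groups}.

\begin{definition}
A selection has \emph{single type} if its local groups are almost simple with a transitive socle $T$. It has \emph{double type} if they have a normal subgroup $T\times T$, with $T$ non-abelian simple, that acts on the fiber as it does on $T$ by left and right multiplication. A selection of one of these types is a \emph{simple witness}, of \emph{size} $2|I|$.
\end{definition}

In both types the socle of a local group has trivial centralizer, and the quotient by the socle embeds into $\Out(T)\times C_2$. So all chief factors of a local group have rank at most $2$. Every normal subgroup of a local group is an extension of its own socle, which is trivial, $T$ or $T\times T$, by a solvable group, and it acts faithfully on this socle.

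\paragraph{Collecting local objects}
Let $K\le G$ have right transversal $(g_i)_{i\in I}$. Suppose $x$ is an $A$-fixed object and $\psi$ is a $K$-equivariant map. Put $x_i:=\psi(x^{g_i^{-1}})$, and suppose that $K$ does not fix $x_{i_0}$. If $a\in A$ and $Kg_ia=Kg_j$, then $x_j$ is the image of $x_i$ under $g_iag_j^{-1}\in K$. So the set of those $i$ with $x_i\in x_{i_0}^K$ is $A$-invariant. If it is not all of $I$, it is an affine witness of size $|I|$. Otherwise write $x_i=x_{i_0}^{k_i}$ and let $L$ be the stabilizer of $x_{i_0}$. Then the cosets $Lk_ig_i$ form a selection. We mostly use this with the strings of Theorem~\ref{thm:short} as the $x_i$, so that $L$ and the $k_i$ can be computed in affordable time.

\begin{lemma}\label{la:normal}
Let a selection be given, together with a normal subgroup $K_0$ of $K$ contained in $L$. In polynomial time one finds a chief factor $W$ of $K/K_0$, of rank $r$ say, and a witness as follows.
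\begin{enumerate}
\item If $W$ is abelian, the witness is affine and has size $r|I|$.
\item Otherwise the witness is simple and has an index set of size at most $\max\{r,\binom r2\}|I|\le2^{r-1}|I|$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a chief series from $K$ down to $K_0$, let $R$ be the first term with $LR\ne K$, and let $W$ be the factor above it. Replace $L$ by $LR$ and compute modulo $R$. Then $K=LW$, so $W$ is transitive on the fiber.

If $W$ is abelian, then it is regular, the fiber is an affine space, and the local group is primitive. The selection is a point of the affine $G$-space $\prod_iY_i$.

Otherwise choose a minimal set $J$ of simple factors of $W$ such that $L\cap W$ does not project onto their product $W_J$. Then $|J|\le2$. Let $K'$ be the stabilizer of $J$ in $K$, and let $L'$ be the product of $L\cap K'$ with the factors outside $J$. Then $W_J$ is transitive and non-trivial on the cosets of $L'$ in $K'$. Replace each $y_i=Lg$ by the cosets $L'hg$ with $h\in L$. As $K=K'L$, exactly one of these lies over each coset of $K'$ in $Kg$. So we obtain a selection for $L'<K'$.

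If $|J|=2$, then $L\cap W$ projects to a full diagonal subgroup, and the selection has double type. If $|J|=1$, consider the centralizer of $W_J$ in the local group. If it is transitive, then it and $W_J$ are regular, and again we have double type. Otherwise we factor out its orbits and obtain single type.
\end{proof}

To \emph{collect} a family of local objects means to apply the above construction, followed by Lemma~\ref{la:normal} if the outcome is a selection.

\paragraph{Linearizing simple witnesses}
For a non-abelian simple section $T$ of $G$, let $\Delta(T)$ be its natural domain if $T$ is a giant, and the set $T$ otherwise. This set is small. An isomorphism $T\to T'$ is encoded by a permutation matrix over $\mathbb F_2$ indexed by $\Delta(T)\times\Delta(T')$.

For every simple witness, the local group has a small $\mathbb F_2$-module with a vector that is fixed by $L$ but not by $K$. If $T$ is not a giant, the fiber itself is small and we use its permutation module. If $T$ is a giant and the type is single, we use the characteristic vector of an $L$-orbit on $6$-tuples of distinct points of $\Delta(T)$. If the type is double, we use the matching between the two natural domains that is defined by the diagonal subgroup. Transporting this vector to all $y_i$ and taking the direct sum gives the \emph{linearization} of the witness.

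\subsection{Rewriting affine witnesses}

The algorithm maintains a normal subgroup $M_0$ of $G$ that acts trivially on the affine space, or on the set $Y$, of the current witness. Initially $M_0=1$. It works in \emph{phases}. In each phase it fixes a minimal normal subgroup $M/M_0$ of $G/M_0$. The phase ends as soon as $M$ also acts trivially, and then $M_0$ is replaced by $M$.

Whenever the $G$-orbit of the witness $x$ is a single $M$-orbit, we \emph{finish} as follows. For each generator $g$ of $G$ we find $m\in M$ with $x^{gm}=x$. These elements $gm$ together with $M_x$ generate $G_x$, and we return $G':=G_x$.

Let $u$ be an affine witness of size $D$ in characteristic $p$. Pass to the affine hull of $u^G$, and factor out a maximal submodule of its translation space. Now $u$ is a non-fixed point of an affine space $\mathbb A$ over an irreducible module $Z$. We work over the endomorphism field of $Z$, so that $Z$ is absolutely irreducible.

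If $M$ is trivial on $\mathbb A$, the phase ends. If $M$ is trivial on $Z$ but not on $\mathbb A$, then it induces all translations, and we finish by linear algebra.

So assume that $M$ fixes no non-zero vector of $Z$. If $M/M_0$ is abelian, its order is then coprime to $p$. Apply Clifford steps, each time with a chief series that starts at $M_0$ and passes through $M$. Every stabilizer in this process contains $M$. Indeed, a term of the series either contains $M$, or it is a direct factor of $M/M_0$, and in both cases $M$ centralizes the center of its algebra.

We obtain $Z=\bigoplus_{i\in I}Z^{(i)}$ over an extension field. Correspondingly $\mathbb A=\prod_{i\in I}\mathbb A^{(i)}$, where $\mathbb A^{(i)}$ is the quotient of $\mathbb A$ by the other summands. Let $K$ be the stabilizer of $Z^{(1)}$, let $\delta:=\dim Z^{(1)}$, and let $u_i\in\mathbb A^{(1)}$ be the projection of $u^{g_i^{-1}}$. Note that $\delta|I|\le D$. The group $K$ has at most one fixed point in $\mathbb A^{(1)}$. Not all $u_i$ are equal to it, since $u$ is not fixed by $G$. So some $u_i$ is not fixed by $K$.

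Let $K_0$ consist of the elements of $K$ that act on $Z^{(1)}$ by scalars. By Theorem~\ref{thm:structure}(1) we can compute $K_0$, and $K/K_0$ is short if $D$ is small. No element of $K$ acts on $\mathbb A^{(1)}$ as a non-trivial translation. To see this, note that the image of $M$ has no non-trivial normal $p$-subgroup. So it intersects the normal subgroup of translations trivially and centralizes it, while $M$ fixes no non-zero vector. In particular, if $K_0$ is non-trivial on $Z^{(1)}$, then it acts on $\mathbb A^{(1)}$ as a cyclic group of homotheties, whose center is fixed by $K$. In that case we take this center as the origin. There are three cases.
\begin{enumerate}
\item[(A1)] $K_0$ is trivial on $Z^{(1)}$, and hence on $\mathbb A^{(1)}$. Apply Theorem~\ref{thm:short} to the lines through the vectors $(1,u_i)$ in homogeneous coordinates, and collect the strings.
\item[(A2)] $K_0$ is non-trivial on $Z^{(1)}$ and $\delta>1$. Apply Theorem~\ref{thm:short} to the lines spanned by the $u_i$, and collect the strings. Here $u_i=0$ gets the dummy value.
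\item[(A3)] $\delta=1$. Then $K$ acts by a non-trivial character $\chi$. Choose a prime $e$ dividing $|\chi(K)|$ and collect the field elements $u_i^{|\chi(K)|/e}$, on which $K$ acts through a group of order $e$.
\end{enumerate}

\begin{lemma}\label{la:affine-size}
The new witness has size at most $D$.
\end{lemma}

\begin{proof}
In (A3) its size is $|I|$. In the other cases it is $|I|$, or $r|I|$ for the rank $r$ of an abelian chief factor of $K/K_0$, or at most $2^r|I|$ for the rank $r$ of a non-abelian one. By Theorem~\ref{thm:structure}(1), each of these is at most $\delta|I|$.
\end{proof}

\subsection{Rewriting simple witnesses}

Linearizing a simple witness increases its size. We can only allow this if $|I|$ is bounded in terms of $n$ alone, so we first show how to shrink $I$.

Call a block $C\subseteq I$ of $G$ \emph{diagonal} if $|C|>1$ and $G_{(C)}$ has the same kernel on all fibers $Y_i$ with $i\in C$.

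\begin{lemma}\label{la:diagonal}
If $|I|>n^4$, then one can find a diagonal block in polynomial time.
\end{lemma}

\begin{proof}
For a block $C$ let $R_C$ be the group induced by $G_{(C)}$ on $Y_C$. It is a subdirect product of normal subgroups of local groups. So the last term $R_C^\infty$ of its derived series is a direct product of simple groups. There are at most $n$ of them, as $|R_C|$ divides $n!$. A fixed number $f(C)\le2$ of them acts non-trivially on each fiber, and the kernel of $R_C$ on that fiber is their centralizer.

Group the elements of $C$ by these sets of factors. This partitions $C$ into at most $n^2$ blocks $C'$, and $f(C')\ge f(C)$. If $f(C')=f(C)$, then the kernel of $G_{(C')}$ on every fiber over $C'$ is the centralizer of the same factors. So in this case $C'$ is diagonal, provided that $|C'|>1$.

If $f(I)=0$, then $I$ is diagonal. Otherwise we refine twice, starting from $I$. In one of the two steps $f$ does not increase, and all blocks have size at least $|I|/n^4>1$.
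\end{proof}

\begin{lemma}\label{la:coarsen}
Given a simple witness of small size and a diagonal block, one can compute a witness of no larger size in affordable time. If this operation is applied twice in a row and the result is still simple, then the index set has become smaller.
\end{lemma}

\begin{proof}
We first find a diagonal block $C$ such that $G_C^{Y_C}$ is short and every non-abelian chief factor of $G_C^C$ has rank at most $\log|C|$. For a diagonal block the kernel of $G_C^{Y_C}\to G_C^C$ is a normal subgroup of a local group, so it suffices that $G_C^C$ be short.

Let $C_0$ be the given block, let $P:=G_{C_0}^{Y_{C_0}}$, and let $R$ be the kernel of $P$ on $C_0$. If $C_P(\Soc R)=1$, then $P/R$ is solvable of order at most $2d^2$, and we take $C=C_0$. Otherwise let $V\le C_P(\Soc R)$ be a minimal normal subgroup of $P$. It intersects $R$ trivially, so it has an orbit $O\subseteq C_0$ with $|O|>1$.

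Suppose $V$ is abelian. Let $C\subseteq O$ be a minimal block of size greater than one. Then $G_C^C$ is primitive of affine type. It is short by Theorem~\ref{thm:length}, and the bound on ranks holds by Theorem~\ref{thm:structure}(2). Local groups have no non-trivial abelian normal subgroups, so an element of $V$ that fixes a point of $C$ is trivial on $Y_C$. Put $V':=V_C^{Y_C}$.

Suppose $V$ is non-abelian. Take $C=O$, and let $V'=T^r$ be the product of those simple factors of $V$ that act non-trivially on $C$. Let $m\ge5$ be the minimal degree of $T$. The orbits of one factor are blocks of size between $m$ and $|T|$. The other factors that fix these blocks act semi-regularly on each of them, so there is at most one such factor. By induction, $|C|\ge m^{r/2}\ge2^r$. The centralizer of $V'$ in $G_C^C$ is semi-regular, and the quotient by it lies between $T^r$ and $\Aut(T)\wr S_r$. As $|\Out(T)|\le m$, the group $G_C^C$ is short and satisfies the bound on ranks.

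In both cases $V'$ is a normal subgroup of $G_C^{Y_C}$ that acts faithfully and transitively on $C$. Hence it centralizes the kernel of the action on $C$, and it follows that $C$ is diagonal.

Now let $k:=|C|$. The restriction of the linearization to $C$ is a vector in a small module for $G_C^{Y_C}$, and it is not fixed. We apply Theorem~\ref{thm:short} in homogeneous coordinates, and we collect over the $|I|/k$ conjugates of $C$.

By Lemma~\ref{la:wreath}, all chief factors of $G_C^{Y_C}$ have rank at most $2k$. So an affine outcome has size at most $2|I|$. Suppose the outcome is simple and stems from a chief factor of rank $r$. If this is a chief factor of $G_C^C$, then the new index set has size at most $2^{r-1}|I|/k\le|I|/2$. Otherwise $r\le2$, where $r=1$ if the old witness has single type, and the new index set has size at most $r|I|/k\le|I|$. Equality forces $r=k=2$ and $|J|=1$ in the proof of Lemma~\ref{la:normal}. Then the new local group has only one non-abelian composition factor. So the new witness has single type, and the next application decreases the index set.
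\end{proof}

We call this operation \emph{coarsening}. A simple witness is treated by the first of the following rules that applies.

\begin{enumerate}
\item[(S1)] If $|I|>n^4$, coarsen, using Lemma~\ref{la:diagonal}.
\item[(S2)] If $M$ acts non-trivially on $I$, replace the witness by its linearization.
\end{enumerate}

In the remaining cases $M$ induces a non-trivial normal subgroup of each local group. So $M/M_0=\prod_{l\in J}T_l$ is non-abelian, with $|J|\le n$. On each fiber one or two of the $T_l$ act non-trivially, and each of these is transitive on it. In double type, a point of a fiber is determined by its stabilizer in the socle, which is the graph of an isomorphism between the two simple factors.

\begin{enumerate}
\item[(S3)] \emph{Single type.} If some $T_l$ acts on several fibers, then their indices form a diagonal block, and we coarsen. Otherwise $M$ is transitive on $\prod_iY_i$, and we finish.

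\item[(S4)] \emph{Double type, with one $T_l$ acting on each fiber.} Let $T_i'$ be the other factor of the socle at $i$. Then $y_i$ is an isomorphism $\gamma_i\colon T_l\to T_i'$. Let $v$ be the direct sum of the matrices of $\gamma_i^{-1}\gamma_j$, over all pairs $(i,j)$ with the same factor $T_l$. The group $M$ acts trivially on the module containing $v$, and $A$ fixes $v$. If $G$ does not fix $v$, then $v$ is the new witness. Otherwise, for $g\in G$ choose $m\in M$ such that $y^{gm}$ agrees with $y$ at one index for each $l$. Both families have the same vector $v$, so they are equal, and we finish.

\item[(S5)] \emph{Double type, with two of the $T_l$ acting on each fiber.} Then $I$ is the edge set of a multigraph on $J$, and $y$ labels the edges with isomorphisms. The \emph{value} of a walk is the composition of its labels.

If all closed walks have value $1$, then the same is true for $y^g$, for every $g\in G$. Choose $m\in M$ such that $y^{gm}$ agrees with $y$ on a spanning forest. Then $y^{gm}=y$, and we finish.

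Otherwise let $h$ be the least length of a closed walk with a non-trivial value, and let $a:=\lfloor(h-1)/2\rfloor$. As $2a<h$, any two walks of length at most $a$ with the same ends have the same value. These values and $h$ are found by breadth-first search. Consider all pairs $(l,w)$ where $w$ is a walk of length $h-2a\in\{1,2\}$ whose ends can both be reached from $l$ by walks of length $a$. Closing up $w$ by these two walks gives a well-defined automorphism of $T_l$. The new witness is the direct sum of the matrices of all these automorphisms. It is fixed by $A$. It is not fixed by $M$, because one of the automorphisms is non-trivial.
\end{enumerate}

Whenever we finish in (S3)--(S5), the group $M_y/M_0$ is a product of point stabilizers, is trivial, or is a product of diagonal subgroups, respectively. So it can be computed in polynomial time.

\subsection{The algorithm}

\begin{lemma}\label{la:progress}
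Given an affine witness of size at most $n$, one can compute a group $G'$ with $A\le G'<G$ in affordable time.
\end{lemma}

\begin{proof}
We apply the above rules until one of them finishes. Rules (S2), (S4) and (S5) are only used for $|I|\le n^4$. So they produce witnesses of size at most $N^c$ for an absolute constant $c\ge1$. By Lemmas~\ref{la:affine-size} and~\ref{la:coarsen}, no other step increases the size. Thus all witnesses have size at most $N^c$, and every step is affordable. The characteristic of an affine witness is $2$ or a prime divisor of $|G|$, so it is at most $d$.

There are at most $\log|G|$ phases, and by Lemma~\ref{la:coarsen} there are $\CO(N^c)$ consecutive coarsenings. It remains to show that a phase contains only boundedly many other steps. Every such step on a simple witness finishes or produces an affine witness, so it suffices to count the steps on affine witnesses.

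Suppose $M/M_0$ is abelian. In a step on an affine witness, homogeneity implies that $M$ acts on $Z^{(1)}$ by scalars, and it does so non-trivially. So (A2) or (A3) applies. After (A2), $M$ acts trivially because $M\le K_0$, and the phase ends. After (A3), $M$ acts by translations, so the next step finishes or ends the phase.

Suppose $M/M_0$ is non-abelian. Call a simple witness \emph{good} if $M$ acts trivially on its index set. If we collect over the cosets of a subgroup $K\ge M$, then the phase ends or the result is good. Indeed, $M$ normalizes all simple factors of the non-abelian chief factors of $K/M_0$, so $M\le K'$ in Lemma~\ref{la:normal}. Moreover, a normal product of non-abelian simple groups in a primitive affine group is trivial, so $M$ acts trivially on an affine outcome. This argument applies to all steps on affine witnesses and to the coarsening of good witnesses. Hence, after the first step on an affine witness, only (S5) can lead to another affine witness in the same phase.

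On each $M$-composition factor of the module built in (S5), at most one $T_l$ acts non-trivially. In the following step $Z^{(1)}$ is a homogeneous $M$-module, so at most one $T_l$ acts on each fiber of the resulting witness. Coarsening preserves this property, because it uses diagonal blocks. So (S5) is not applied again in this phase.
\end{proof}

\begin{theorem}\label{thm:strings}
Let $G\le\Sym(\Omega)$ be a $\Gd$-group of degree $n$, where $d\ge3$, and let $\Fx,\Fy$ be strings on $\Omega$. Then $\Iso_G(\Fx,\Fy)$ can be computed deterministically in time $2^{\CO((\log d\,\log\log d)^2)}\cdot n^{\CO(\log\log d)}$.
\end{theorem}

\begin{proof}
We first compute $A:=\Iso_G(\Fx,\Fx)$. If all generators of $G$ preserve $\Fx$, then $A=G$. Otherwise some color class of $\Fx$ is an affine witness of size $n$. We replace $G$ by the proper subgroup provided by Lemma~\ref{la:progress} and repeat. This happens at most $\log|G|$ times, so the total time is $N^{\CO(\log\log d)}$.

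For two strings, let $G\wr C_2\in\Gd$ act on two copies of $\Omega$ that carry $\Fx$ and $\Fy$. The set $\Iso_G(\Fx,\Fy)$ is read off from the automorphisms that swap the two copies.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Isomorphism for graphs of moderate degree}

\begin{theorem}[\cite{Luks82,BL83}, see {\cite[Theorem 8.1]{GNS18}}]\label{thm:reduction}
Isomorphism of graphs of maximum degree $d$ can be decided with an oracle for String Isomorphism over $\Gd$-groups, in time bounded by a polynomial that is independent of $d$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Answer the queries of Theorem~\ref{thm:reduction} by Theorem~\ref{thm:strings}.
\end{proof}

\begin{corollary}
If $3\le d\le2^{\sqrt{\log n}/\log\log n}$, then isomorphism of $n$-vertex graphs of maximum degree $d$ can be tested in time $n^{\CO(\log\log d)}$.
\end{corollary}

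\begin{proof}
In this range $(\log d)^2\log\log d=\CO(\log n)$.
\end{proof}

\subsection{Coset intersection}

\begin{corollary}
Cosets of two $\Gd$-groups $G_1,G_2\le\Sym(\Omega)$ can be intersected within the time bound of Theorem~\ref{thm:strings}.
\end{corollary}

\begin{proof}
Let $G_1\times G_2$ act on $\Omega\times\Omega$. A pair $(g_1,g_2)$ preserves the diagonal if and only if $g_1=g_2$.
\end{proof}

\section{Concluding Remarks}

We have shown that the quasipolynomial cost caused by the degree can be almost entirely separated from the number of vertices. The proof replaces Luks's recursion by a non-branching sequence of witnesses, and it relies on linear representations even though the input is purely combinatorial.

We expect that a running time of $d^{\CO(\log d)}\cdot n^{\CO(1)}$ is achievable. It would put isomorphism of graphs of degree up to $2^{\sqrt{\log n}}$ into polynomial time. The main obstacle for our method is the coloring in Section~\ref{sec:short}, which breaks symmetric groups of degree about $\log n$ into pieces that can be enumerated. A concrete test case is whether the stabilizer in $S_k$ of a subspace of the space of functions $\{0,1\}^k\to\mathbb F_2$ can be computed in time $2^{\CO(k)}$.

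For a running time of $n^{o(\log n)}$ on general graphs, one would also have to avoid enumerating a single large classical group. Already for String Isomorphism this includes deciding equivalence of two vectors of $\Lambda^{m/2}(\mathbb F_2^m)$ under $\GL(m,2)$ in time $2^{o(m^2)}$. We leave this question open as well.

\end{document}
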